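\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multiplicity of maps from closed manifolds to Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57Q35, 55M25, 55R80}
\keywords{multiplicity of maps, piecewise linear manifolds, configuration spaces}

\begin{abstract}
We map every closed piecewise linear $n$-manifold to $\R^n$ with at most $2\lceil n/2\rceil$ points in each fiber. This improves Gromov's bound $4n$, is asymptotically optimal, and is optimal when $n$ is twice a prime.
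\end{abstract}

\maketitle

\section{Introduction}

In~\cite[p.~447]{gr2010} Gromov noted that every $n$-manifold can be mapped to $\R^n$ with multiplicity at most $4n$, where the \emph{multiplicity} of a map is the largest cardinality of a fiber. The lower bounds of~\cite{kar2010,bk2016}, which come from the cohomology of configuration spaces, reach $n/2+1$, for example for $\R P^n$ with $n=2^l-2$. Here we close this gap asymptotically, and close it completely in infinitely many dimensions.

\begin{thm}\label{upper}
Let $M$ be a closed connected PL $n$-manifold, orientable or not. Then there exist a PL map $M\to\R^n$ of multiplicity at most $2\lceil n/2\rceil$ and a PL map $M\to S^n$ of multiplicity at most $n$.
\end{thm}

This is the main result. It applies in particular to smooth manifolds, with any smooth triangulation. It is complemented by the following estimate.

\begin{thm}\label{lower}
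Let $p$ be a prime and $n\ge 2p$. Then every continuous map $\mathbb CP^p\times (S^1)^{n-2p}\to\R^n$ has multiplicity at least $2p$.
\end{thm}

Denote by $m(n)$ the least number such that every closed PL $n$-manifold has a continuous map to $\R^n$ of multiplicity at most $m(n)$. For large $x$ the interval $[x-x^{0.525},x]$ contains a prime~\cite{bhp2001}, so we obtain:

\begin{cor}
$m(2p)=2p$ for every prime $p$, and $n-O(n^{0.525})\le m(n)\le n+1$ in general.
\end{cor}

We do not determine $m(n)$ exactly for all $n$, and we make no claim about generic smooth maps.

In~\cite[Problem~1.1]{kar2011} Karasev asked for the least multiplicity $\varkappa(n)$ of a map $\R P^n\to S^n$, the known upper bound being $4n$. Theorem~\ref{upper} gives $\varkappa(n)\le n$. Thus the inequality $\varkappa(n)\ge n+1$, which by~\cite{kar2011} would yield Gr\"unbaum's conjecture on concurrent affine diameters for strictly convex bodies, fails in every dimension.

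The proof of Theorem~\ref{upper} starts from a map to $\R^{n-1}$ with one-dimensional fibers, whose components are then separated by one more coordinate. As we recall it, this is also the idea behind Gromov's estimate. The new step is to cut all cycles in the fibers by only $n$ discs. Each disc is then opened into a sheet, as in the construction and stabilization of branched coverings~\cite{al1920,be1979}, and the remaining trees are collapsed using the results of Cohen~\cite{co1967}.

\section{Cutting the fibers by discs}

Except in Theorem~\ref{lower} and its proof, all maps and manifolds are PL, and polyhedra are compact. We use freely the basic facts on balls and regular neighborhoods from~\cite{rs1972}. A set of negative dimension is empty. A \emph{leaf} of a map is a connected component of a fiber, and a \emph{cycle} is a simple closed curve in a leaf.

\begin{defn}
A map $f$ of a closed connected $n$-manifold $M$ onto a polyhedron $Q$ is \emph{thin} if its fibers have dimension at most $1$ and every point is of one of three kinds.

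1) A \emph{regular point} has a neighborhood homeomorphic to a product $C\times[-1,1]$ in which the fibers of $f$ are the segments $\{z\}\times[-1,1]$.

2) A \emph{saddle} has valence $4$ in its leaf, and some neighborhood of it contains no cycles.

3) A \emph{center} is isolated in its fiber. The centers are required to form a closed set $\Sigma$ of dimension at most $n-2$.
\end{defn}

A leaf that is not a center is a graph, and its first Betti number $b_1$ exceeds the number of its saddles by one.

\begin{defn}
A \emph{cross-section} is a compact $(n-1)$-submanifold $S\subset M$ such that $f|_S$ is injective, $S$ contains no saddles, and $S\cap\Sigma\subset\partial S$. It \emph{cuts} a cycle if the cycle meets $\inte S$.

Two cross-sections through a center $x$ are \emph{parallel at $x$} if the germ of one at $x$ is carried to the germ of the other by a homotopy that fixes the centers and moves all other points along their leaves through regular points.
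\end{defn}

Cross-sections parallel at $x$ cut the same cycles near $x$. They are also parallel at their centers close to $x$.

\begin{defn}
A \emph{frame} assigns to every center $x$ a finite set $\B(x)$ of germs of cross-sections through $x$, subject to the following conditions.

(F1) In some triangulation of $M$, the sets $\B(x)$ for all $x$ in one open simplex of $\Sigma$ consist of germs of the same cross-sections, and these are subcomplexes.

(F2) Distinct members of $\B(x)$ meet only in $\Sigma$, and every cycle close enough to $x$ is cut by one of them.

(F3) If a center $x'$ is close enough to $x$, then each $S'\in\B(x')$ is parallel at $x'$ to some member of $\B(x)$. Moreover, near $x'$ every member of $\B(x)$ either coincides with $S'$ or meets it only in $\Sigma$.

The \emph{weight} of $y\in Q$ is
$$
w(y)=b_1(f^{-1}(y))+\sum_{x\in\Sigma\cap f^{-1}(y)}|\B(x)|.
$$
The frame is \emph{sparse} if $\dim\{y: w(y)\ge j\}\le n-j$ for all $j\ge1$.
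\end{defn}

The non-central leaves near a center $x$ are small and contain cycles. Hence $\B(x)\ne\emptyset$, and $w\ge1$ everywhere.

Theorem~\ref{upper} will be deduced from the next two statements.

\begin{thm}\label{cut}
Let $f\colon M\to Q$ be a thin map with a sparse frame, and let $c\ge n\ge3$. Then there exist cross-sections $E_1,\dots,E_c$, each an $(n-1)$-disc, such that:

1) they meet each other only in $\Sigma$;

2) every cycle is cut by one of them;

3) for every center $x$, each member of $\B(x)$ is parallel at $x$ to some $E_i$, and near $x$ it meets every $E_i$ only in $\Sigma$;

4) a nonempty open subset of $Q$, given in advance, contains an $(n-1)$-simplex that lies in every $f(\inte E_i)$ and over which $f$ is a trivial circle bundle.
\end{thm}

\begin{thm}\label{exist}
Every closed connected $n$-manifold, $n\ge3$, has a thin map $f$ onto a polyhedron $Q\subset\R^n$ with a sparse frame, such that the first $n-1$ coordinates of $f$ are locally injective on the interior of every cross-section.
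\end{thm}

The frame in Theorem~\ref{exist} is obtained by applying Theorem~\ref{cut} to the links of the centers. This is the purpose of Claim~3.

\section{Topological facts}

\subsection{Simplicial thin maps}\label{simplicial}

Triangulate $M$ and $Q$ so that a thin map $f$ is simplicial. The kind of a point is then constant on open simplices. A simplex is either embedded by $f$ or contains exactly one \emph{vertical} edge, that is, an edge mapped to a point.

For an interior point $x$ of a vertical edge $e$ put
$$
H_x=(x*\Lk e)\setminus\Lk e.
$$
This open $(n-1)$-disc consists of regular points. The map $f$ is injective on it near $x$, and therefore on the whole cone. The image $f(H_x)$ is a union of open simplices. The discs $H_x$ are pairwise disjoint and miss all simplices embedded by $f$.

Let $\sigma\subset\Sigma$ be a $k$-simplex. Choose derived subdivisions for which $f$ remains simplicial. Denote by $D(\sigma)$ the dual cell and by $L(\sigma)$ its boundary, an $(n-k-1)$-sphere. The star of the barycenter of $\sigma$ is
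$$
\partial\sigma*D(\sigma)=\sigma*L(\sigma),
$$
and on it $f$ is the join of the embedding $f|_\sigma$ with $f|_{L(\sigma)}$. No vertex of $\sigma$ lies on a vertical edge, so $L(\sigma)$ and the star are unions of leaves. Hence $f|_{L(\sigma)}$ is thin.

A subcomplex containing $\sigma$ meets the star in the join of $\sigma$ with its trace on $L(\sigma)$. Taking the trace on $L(\sigma)$ lowers the dimension of a union of open simplices by at least $k+1$. The same holds for the link of $f(\sigma)$ in $Q$.

\subsection{Sliding along the leaves}

We measure length along the leaves by the $\ell_1$-norm in barycentric coordinates. Then motion along the leaves through regular points is piecewise linear in the starting point and in the distance.

\begin{lem}\label{slide}
Let $X$ be a finite union of cross-sections such that $f$ is locally injective on $X\setminus\Sigma$, and let $\rho\ge0$ be a PL function on $X$ vanishing on $X\cap\Sigma$. Then for some $\eps>0$ a point $x\in X\setminus\Sigma$, moved along its leaf by a distance at most $\eps\rho(x)$, neither reaches a saddle nor returns to $X$.
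\end{lem}

\begin{proof}
Let $\delta(x)$ be the least distance needed to reach a saddle or to return to $X$. This function is linear on each open simplex of a suitable triangulation, and locally bounded away from zero on $X\setminus\Sigma$. Its linear extension to a closed simplex is therefore nonnegative at all vertices and positive at the vertices outside $\Sigma$. So it dominates a positive multiple of $\rho$.
\end{proof}

If a cross-section $E$ is a disc, then $E\setminus\Sigma$ is simply connected. So the leaves can be oriented consistently along it, and $E$ can be slid in either direction.

\subsection{Collapsing trees}

The next lemma is due to Cohen~\cite{co1967}. Recall that collapsing every leaf of a PL map to a point gives a polyhedron, the \emph{leaf space}, through which the map factors by PL maps.

\begin{lem}\label{cohen}
Let $M$ be a closed manifold, and suppose that every leaf of a map $h\colon M\to N$ is a tree or a point. Then the leaf space of $h$ is PL homeomorphic to $M$. In particular, if every fiber of $h$ has at most $c$ components, then some map $M\to N$ has multiplicity at most $c$.
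\end{lem}

\begin{proof}
Make the quotient map $q$ simplicial. By~\cite[Section~5]{co1967}, the preimage of the dual cone of a $k$-simplex $\tau$ is an $(n-k)$-manifold, where $n=\dim M$. It is bounded by the preimage of the base of the cone, and it collapses onto the fiber of $q$ over the barycenter of $\tau$. This fiber is collapsible, so the preimage is a ball. Now map these balls onto the dual cones by coning, in the order of increasing dimension.
\end{proof}

\subsection{General position}

\begin{lem}\label{gp}
Let $g\colon P\to\R^n$ be linear and injective on each simplex of a triangulation of $P$. After a small generic perturbation of $g$ at the vertices of the barycentric subdivision, $g$ is still injective on each original simplex, and any distinct original open simplices $s_1,\dots,s_l$ satisfy
$$
\dim\bigcap_i g(s_i)\le n-\sum_i(n-\dim s_i).
$$
\end{lem}

\begin{proof}
A linear embedding of a finite complex remains an embedding when its vertices are moved slightly. This gives the first claim.

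Order the $s_i$ by increasing dimension and take $x_i\in s_i$. In the subdivision, $x_i$ has a positive coordinate at the barycenter of $s_i$ and zero coordinates at the barycenters of $s_j$ with $j>i$. So $g(x_1)=\dots=g(x_l)$ imposes $n(l-1)$ independent linear conditions on the values of $g$ at the vertices. By a semialgebraic dimension count, for generic values the solutions $(x_1,\dots,x_l)$ form a set of dimension at most $\sum\dim s_i-n(l-1)$.
\end{proof}

\subsection{Labelled families}

Let $\Gamma$ be a graph, possibly with finitely many points removed. Suppose a set of \emph{labels} is given. Each label has one of $c$ colors and \emph{marks} a finite set of points inside the edges of $\Gamma$. We assume that the labels of any one color together mark a point on every cycle.

A \emph{family} over a polyhedron $Y$ is a finite collection of subpolyhedra of $Y$, each carrying a label, in which members of the same color are disjoint. It is \emph{complete} if for every $y\in Y$ the labels of the members containing $y$ mark every cycle.

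\begin{lem}\label{extend}
Let $Y_0\subset Y$ be polyhedra, $\dim(Y\setminus Y_0)\le k$, and $c\ge b_1(\Gamma)+k$. Then every complete family over $Y_0$ extends to a complete family over $Y$ in the following way. Each old member is enlarged, outside $Y_0$, to a polyhedron that collapses onto it. The new members are collapsible and disjoint from $Y_0$.
\end{lem}

\begin{proof}
We use induction on $c$. There is nothing to do if $b_1(\Gamma)=0$. Adding one simplex at a time, we may assume that $Y$ is a simplex $\Delta$ and $Y_0=\partial\Delta$. Call a label \emph{useful} if it marks a cycle. Removing the marks of a useful label lowers $b_1$.

If $\Delta$ is a point, choose successively at most $b_1(\Gamma)$ labels of distinct colors, each useful in what remains of $\Gamma$. Otherwise write
$$
\Delta=(\partial\Delta\times[0,3])\cup\Delta',\qquad \partial\Delta'=\partial\Delta\times3.
$$
Over $\partial\Delta\times[0,1]$ extend all members as products, except for the members of color $c$ whose labels are not useful. Let $A_1,\dots,A_r$ be the remaining members of color $c$. Take disjoint regular neighborhoods $N_l$ of the $A_l$ in $\partial\Delta$, and let $Z$ be the closure of the complement of their union.

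The first $c-1$ colors are complete over $Z$, and we extend them as products over $Z\times[1,2]$. By induction they extend over $\partial\Delta\times2$, which has dimension at most $k-1$.

Add $N_l\times[1,2]$ to the member $A_l\times[0,1]$. On the frontier of $N_l\times[1,2]$ the first $c-1$ colors are complete for $\Gamma$ with the marks of $A_l$ removed. This graph has smaller $b_1$, so by induction they extend over $N_l\times[1,2]$.

Next extend the first $c-1$ colors as products over $\partial\Delta\times[2,3]$. Make $\Delta'$ a new member with a useful label of color $c$, and remove its marks from $\Gamma$. By induction the other colors extend over $\Delta'$. Every enlargement made above collapses onto the member that was enlarged.
\end{proof}

\subsection{Cycles of bounded mass}

Consider the free abelian group on $S^N$ with the base point as zero. By~\cite{dt1958} it is a $K(\mathbb Z,N)$, and the inclusion of $S^N$ generates $\pi_N$. Let $\mathcal Z$ be its compact subspace consisting of the sums
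$$
a_1+\dots+a_{p-1}-b_1-\dots-b_{p-1}.
$$

\begin{lem}\label{cycles}
If $N\ge2p$, then $H^{N+2p-2}(\mathcal Z;\mathbb F_p)=0$.
\end{lem}

\begin{proof}
Filter $\mathcal Z$ by the number $k\le2p-2$ of points in the support. A stratum with $k\ge1$ is a disjoint union of quotients $F_k/G$. Here $F_k$ is the configuration space of $k$ ordered points in $\R^N$, and $G$ permutes the points with equal coefficients.

No coefficient occurs more than $p-1$ times, so $|G|$ is prime to $p$. By the transfer (compare~\cite[Section~3]{kv2011}), $H_c^j(F_k/G;\mathbb F_p)$ embeds in $H_c^j(F_k;\mathbb F_p)\cong H_{kN-j}(F_k;\mathbb F_p)$.

The homology of $F_k$ lies in the degrees $i(N-1)$ with $0\le i\le k-1$, see~\cite{fh2001}. So a nonzero group has either $j=N+k-1\le N+2p-3$, or $j\ge2N>N+2p-2$.
\end{proof}

\section{Proof of Theorem~\ref{cut}}

The disc $E_i$ will be a neighborhood of a collapsible polyhedron of color $i$. This polyhedron consists of pieces, lying in auxiliary discs called hosts, and of arcs joining the pieces.

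\subsection{The hosts}

Take a triangulation as in (F1) for which $f$ is simplicial, and write $\B(\sigma)$ for the frame on an open simplex $\sigma\subset\Sigma$. Let $V_\sigma$ be the set of points whose coordinate at the barycenter of $\sigma$, in a derived subdivision, is at least $1/(n+2)$. The interiors of these shrunken stars cover $\Sigma$, and two of them meet only if one of the simplices is a face of the other.

Let $\sigma'$ be a face of $\sigma$, possibly equal to it, and let $S'\in\B(\sigma')$ and $S\in\B(\sigma)$. By (F2) and (F3), the closed stars of $\sigma$ in $S'$ and in $S$ either coincide or meet only in $\Sigma$. So Lemma~\ref{slide} applies to the union of such a pair of stars. It also applies to the union of all the discs $S\cap V_\sigma$, $S\in\B(\sigma)$.

Let $\rho\ge0$ be a PL function on $M$ vanishing exactly on $\Sigma$. Slide each disc $S\cap V_\sigma$ in a chosen direction by the distance $i\eps\rho$, where $i=1,\dots,c$. The results are \emph{hosts of color $i$}. For small $\eps$, hosts of different colors meet only in $\Sigma$. Moreover, near any center $x$ these hosts meet the members of $\B(x)$ only in $\Sigma$.

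Now subdivide so that $f$ is simplicial, these hosts are subcomplexes, and some top simplex of $Q$ lies in the open set of Claim~4. On every vertical edge choose distinct interior points $x_1,\dots,x_c$, and declare the open disc $H_{x_i}$ of Section~\ref{simplicial} to be a further host of color $i$. Hosts of different colors still meet only in $\Sigma$.

For an open simplex $\tau$ of $Q$ let $\Gamma_\tau$ be the fiber over a point of $\tau$, with every center $x$ replaced by $|\B(x)|$ loops, one for each member of $\B(x)$. Sparseness gives
\begin{equation}\label{rank}
b_1(\Gamma_\tau)+\dim\tau\le n\le c.
\end{equation}
In particular $\dim Q=n-1$, and over an open $(n-1)$-simplex $f$ is a trivial circle bundle.

The hosts $H$ with $\tau\subset f(H)$ serve as labels for $\Gamma_\tau$. If the point of $H$ in the fiber is interior to $H$, then $H$ marks that point. If it is a center $x$, then $H$ marks the loops of those members of $\B(x)$ that are parallel to $H$ at $x$. Otherwise $H$ marks nothing. The hosts of any one color mark every cycle: the discs $H_x$ mark the edges, and the other hosts mark the loops by (F3).

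\begin{lem}\label{open}
Suppose some hosts mark all cycles of $\Gamma_\tau$, and $\tau$ is a face of $\tau'$. Then those of them that lie over $\tau'$ mark all cycles of $\Gamma_{\tau'}$.
\end{lem}

\begin{proof}
Take $y'\in\tau'$ close to $y\in\tau$. Every leaf over $y'$ is close to a leaf over $y$. If the latter is a center, the claim follows from (F2) and (F3).

Otherwise it is a graph, and there are no centers nearby. Outside small neighborhoods of the saddles, a nearby cycle runs along each edge of this graph at most once. It runs along some edge, because the neighborhoods contain no cycles. The edges used form a nonzero cycle modulo $2$, so one of them is marked at an interior point of a host. This host also cuts the nearby cycle.
\end{proof}

\subsection{The pieces over the $(n-2)$-skeleton}

A \emph{piece} is a collapsible polyhedron $A\subset Q$ together with a host $H$ such that $A\subset f(H)$. We construct pieces so that those of the same color are disjoint, and the hosts of the pieces containing a point $y\in\tau$ mark all cycles of $\Gamma_\tau$.

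We treat the simplices $\tau$ with $\dim\tau\le n-2$ in the order of increasing dimension. By Lemma~\ref{open}, the pieces whose hosts lie over $\tau$ give a complete family on $\partial\tau$. Lemma~\ref{extend} and~\eqref{rank} extend it over $\tau$, and all pieces remain collapsible.

When $\dim\tau=n-2$ we make one preliminary step. For every host $H_x$ over $\tau$ choose its own interior point of $\tau$, and make this point a piece with host $H_x$. Since $b_1(\Gamma_\tau)\le2$ and $c\ge3$, the family over this point can be completed by pieces of other colors. We add these points to $Y_0=\partial\tau$ before applying Lemma~\ref{extend}, and call the pieces with hosts $H_x$ so obtained \emph{bridges}.

\subsection{The top simplices}

Let $\dim\tau=n-1$. Each host over $\tau$ is a section of the circle bundle and marks the only cycle. Write $\tau=(\partial\tau\times[0,2])\cup\tau'$ with $\partial\tau'=\partial\tau\times2$. A piece \emph{enters} $\tau$ if it meets $\partial\tau$ and its host lies over $\tau$. Extend all entering pieces as products over $\partial\tau\times[0,1]$.

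The traces on $\partial\tau\times1$ of the pieces of colors $2,\dots,c$ form a complete family over their union. Since $c-1\ge1+(n-2)$, Lemma~\ref{extend} extends it to a complete family over the whole sphere $\partial\tau\times1$.

Some member $A^*$ of this family has nonempty interior in the sphere. Choose small $(n-2)$-discs $U'\subset\inte U\subset U\subset A^*$ such that $U$ contains no nonempty member. Take a PL function $\varphi\colon\partial\tau\to[3/2,2]$ equal to $3/2$ on $U'$ and to $2$ outside $U$. Enlarge $A^*$ by $A^*\times[1,2]$, and enlarge every other member $A$ by
$$
\{(z,t): z\in A,\ 1\le t\le\varphi(z)\}.
$$
Finally, make $\tau'$ a piece of color $1$, and make an interior point $o_\tau$ of $\tau'$ a piece of each of the other colors. These $c$ pieces are the \emph{hubs} of $\tau$. Now every point of $\tau$ lies in some piece.

\subsection{The arcs}

Lift all pieces to their hosts. We join each piece that meets $\partial\tau\times1$ to the hub of $\tau$ of the same color. Every arc will lie in the host of a piece near the corresponding end.

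A piece of color $i\ge2$ reaches $\partial\tau'$. Join it to $o_\tau$ by an arc in $\tau'$. Choose these arcs so that those of one color meet only at $o_\tau$, and those of different colors meet in finitely many points. Lift them to $M$ avoiding the hub of color $1$, which is possible since a circle without a point is connected. A small shift along the leaves makes lifts of different colors disjoint.

The entering pieces of color $1$ end at $\partial\tau\times1$. Join them to $U'\times2$ by disjoint arcs passing through $\partial\tau\times(1,2)$. This is possible also for $n=3$, by keeping their cyclic order. Lift each arc to the host of its piece until it is inside $U'\times(3/2,2)$. The only piece over this region is $A^*$, so here the lift can pass to the host of the hub while avoiding $A^*$.

We claim that the pieces and arcs of color $i$ form a connected set. Every piece is a hub or is joined to one, because a piece constructed over the $(n-2)$-skeleton enters some top simplex. Now consider two $n$-simplices of $M$ with a common facet. If $f$ embeds the facet, they lie over the same top simplex of $Q$. Otherwise the facet contains a vertical edge, and the corresponding bridge of color $i$ enters the images of both. Since $M$ is connected, the claim follows.

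Keep only the arcs of a spanning tree of the connections between the pieces. We obtain a collapsible polyhedron $X_i\subset M$ on which $f$ is injective, and different $X_i$ meet only in $\Sigma$. Extend the lifted arcs to sections over neighborhoods of their images, agreeing with the hosts near the ends. Together with neighborhoods of the pieces in their hosts, these sections form an $(n-1)$-manifold containing $X_i$, on which $f$ is locally injective.

Let $E_i$ be a small regular neighborhood of $X_i$ in this manifold. It is a disc and a cross-section. Near a center it lies in a host, which gives Claim~1 and the second part of Claim~3. Claim~2 and the first part of Claim~3 hold because all cycles of all the graphs $\Gamma_\tau$ are marked. Claim~4 holds near a point $o_\tau$. \qed

\section{Proof of Theorem~\ref{exist}}

\subsection{A thin map to $\R^{n-1}$}

Let $\pr\colon\R^n\to\R^{n-1}$ be the vertical projection. After a barycentric subdivision, $M$ has a simplicial map onto an $n$-simplex $\Delta\subset\R^n$ that is injective on each simplex. Place $\Delta$ so that no facet is vertical. Choose $o\in\inte\Delta$ so that $\pr(o)$ lies on none of the hyperplanes spanned by the projections of the $(n-2)$-faces.

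Let $\phi$ be an $(n-1)$-simplex of $M$, lying over the facet $\Delta_\phi$. Choose a point $a_\phi$ close to $o$ in the interior of $o*\Delta_\phi$, and call $a_\phi*\Delta_\phi$ the \emph{pocket} of $\phi$. It has no vertical facets.

Subdivide each $\phi$ from an interior point, and then each $n$-simplex from an interior point. Send these new vertices to $a_\phi$ and $o$ respectively. The resulting map $F\colon M\to\R^n$ embeds every original $n$-simplex onto the closure of $\Delta$ with $n+1$ pockets removed. We check that $\pi=\pr\circ F$ is thin.

Interior points of the original $n$-simplices are regular. A small $n$-simplex has the image $s*a_\phi*o$, where $s$ is an $(n-2)$-face of $\Delta$. The points $\pr(a_\phi)$ and $\pr(o)$ lie strictly on the same side of the hyperplane spanned by $\pr(s)$. Hence the points of the original $(n-2)$-skeleton are centers.

Near an interior point $x$ of $\phi$, the manifold is the double of the closed complement of the pocket. If the vertical line through $F(x)$ enters the interior of the pocket, then $x$ is regular. Otherwise the line touches the pocket at one point, and $x$ has valence $4$. By convexity of the pocket, the nearby fibers are locally crosses or pairs of arcs. So $x$ is a saddle.

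A fiber has at most one saddle in each $\phi$. Such a saddle lies in a small simplex of dimension at most $n-2$, and its image depends on $a_\phi$ with a nonzero coefficient. Take the $a_\phi$ generic and count dimensions as in Lemma~\ref{gp}. Since $j(n-2)-(j-1)(n-1)=n-1-j$, we obtain:
\begin{equation}\label{saddles}
\text{the leaves with at least $j$ saddles form a set of dimension at most $n-1-j$.}
\end{equation}
Here the dimension is taken in the leaf space.

\subsection{Simplifying the centers of codimension three}

Make $\pi$ simplicial. If $\sigma\subset\Sigma$ has dimension $n-2$, then the circle $L(\sigma)$ is a leaf. Near an interior point of $\sigma$ the leaf space is a half-space embedded by $\pi$.

Let $\sigma\subset\Sigma$ have dimension $n-3$. On $D(\sigma)$ the map $\pi$ is the cone over a map from the $2$-sphere $L=L(\sigma)$ to a circle $L_0$. By~\eqref{saddles} a leaf in $L$ has at most one saddle. So the leaf space of $L$ is a tree $T$, whose ends are centers and whose vertices of valence three are figure-eight leaves. Denote the quotient map by $q\colon L\to T$.

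At a vertex of valence three, one edge, the \emph{trunk}, consists of circles following both lobes of the figure eight. The map $T\to L_0$ is injective on the two short paths from the trunk to the other edges, since these paths are the images of arcs crossing a lobe.

Subdivide $T$ finely and cut it at the midpoints $z$ of the edges into stars $T_v$ of the vertices $v$. Attach to $L$ a cone $D_z$ over each circle $q^{-1}(z)$. For each $v$, the surface $q^{-1}(T_v)$ and the adjacent discs $D_z$ form a $2$-sphere; attach a cone over this sphere as well. These $3$-balls are glued along the discs $D_z$ in the pattern of a tree. Hence their union $W$ is a $3$-ball with boundary $L$.

Map $W$ to $T\times[0,1]$ conewise: map $L$ to $T\times0$ by $q$, and send the two kinds of apexes to $(z,1)$ and $(v,1)$. Over $T\times[0,1)$ this map is topologically the product of $q$ with an interval. Over $T\times1$ it is one-to-one.

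Replace a smaller concentric copy of $D(\sigma)$ by $W$. Map it by the composition $W\to T\times[0,1]\to L_0\times[0,1]$ into a collar of the corresponding smaller copy of the dual cell of $\pi(\sigma)$. Then take the join with $\pi|_{\partial\sigma}$. This does not change the PL type of $M$. We do it for all $(n-3)$-simplices of $\Sigma$ and denote the new map by $\pi$ again.

The new map is thin, and the points of $\partial\sigma$ are still centers. It satisfies~\eqref{saddles}, because the new leaves have at most one saddle and the new saddles form a set of dimension at most $n-2$. Outside a set of dimension at most $n-4$, the leaf space near a center now has one of two forms. It is either a half-space embedded by $\pi$, or the product of $\R^{n-3}$ with a neighborhood of $(v,1)$ in $T_v\times[0,1]$.

\subsection{The frame in codimensions two and three}

Triangulate again, and let $Y$ be the $(n-4)$-skeleton of $\Sigma$. For an $(n-2)$-simplex $\sigma\subset\Sigma$, let $\B(\sigma)$ consist of the join of $\sigma$ with one point of $L(\sigma)$.

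For an $(n-3)$-simplex $\sigma\subset\Sigma$ there are two cases. The leaf space of $L(\sigma)$ may be an arc embedded by $\pi$. Or it is a tripod, and $\pi$ embeds the two paths from the end of the trunk to the other ends. Lift these one or two paths to arcs in $L(\sigma)$ that avoid the saddle and meet only at a center. Near their ends, choose them to meet the cross-sections already constructed only in $\Sigma$. The arcs cut all cycles of $L(\sigma)$, and all germs of such arcs at a center are parallel. Let $\B(\sigma)$ consist of their joins with $\sigma$.

Conditions (F1)--(F3) now hold on $\Sigma\setminus Y$, and $|\B(x)|\le2$.

\subsection{Induction over the remaining centers}

From now on the leaves are fixed. Let $q\colon M\to P$ be the quotient map onto the leaf space. We consider maps $f=g\circ q$, where $g\colon P\to\R^n$, starting from $f=(\pi,0)$. We maintain the following properties:

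(a) $g$ is finite-to-one, and $f$ embeds the members of the frame;

(b) every regular point is also regular for the map formed by the first $n-1$ coordinates of $f$.

Triangulate so that $q$ is simplicial, $g$ is linear on simplices, and the members of the frame are subcomplexes. Then these properties say that $g$, or its first $n-1$ coordinates, is injective on each of finitely many subcomplexes of $P$. For (b) these are the images of the stars of regular simplices. So both properties survive the perturbation of Lemma~\ref{gp}.

Suppose the frame is defined on $\Sigma\setminus Y$, where $\dim Y\le k\le n-4$. Give a point of $P$ the weight $b_1$ if its leaf is a graph, the weight $|\B(x)|$ if it is a center $x\notin Y$, and the weight $0$ if it is a center in $Y$. Our inductive assumption is that
\begin{equation}\label{weights}
\text{the points of $P$ of weight at least $j$ form a set of dimension at most $n-j$.}
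\end{equation}
For $k=n-4$ this follows from~\eqref{saddles}, $|\B(x)|\le2$, and $\dim\Sigma\le n-2$.

Triangulate $P$ so that the weight is constant on open simplices. By~\eqref{weights}, the weight on a simplex $s$ is at most $n-\dim s$. After applying Lemma~\ref{gp}, the points of $\R^n$ whose preimages have total weight at least $j$ form a set of dimension at most $n-j$.

Now triangulate $M$ so that the perturbed $f$ is simplicial, $Y$ is a subcomplex, and (F1) holds outside $Y$. Let $\sigma$ be a $k$-simplex of $Y$. The sphere $L=L(\sigma)$ misses $Y$ and has dimension $d=n-k-1\ge3$. By Section~\ref{simplicial}, the map $f|_L$ is thin, and the traces of the frame on $L$ form a frame. Its weights do not exceed those of $f$, and all dimensions drop by at least $k+1$. So this frame is sparse.

Theorem~\ref{cut} with $c=d$ gives discs $E_1,\dots,E_d\subset L$. On the interior of $\sigma$ put
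$$
\B(\sigma)=\{\sigma*E_1,\dots,\sigma*E_d\}.
$$
These joins are cross-sections. Claims~1 and~2 of Theorem~\ref{cut} give (F2). Claim~3 gives (F3), since the members of the frame at the nearby centers outside $\sigma$ are the joins of $\sigma$ with their traces on $L$.

The new weight is $d\le n-k$, so~\eqref{weights} is preserved, and $Y$ is replaced by its $(k-1)$-skeleton. When $Y$ becomes empty, one more application of Lemma~\ref{gp} makes the frame sparse. The last assertion of the theorem follows from (b). \qed

\section{Proof of Theorem~\ref{upper}}

The case $n=1$ is clear. Let $n=2$. An orientable surface is the double of a planar one. A nonorientable surface of genus $l$ is obtained from a double covering of a disc, branched at $l$ points, by identifying boundary points under the deck transformation. Both descriptions give maps to the plane of multiplicity $2$.

Let $n\ge3$. Take $f\colon M\to Q\subset\R^n$ from Theorem~\ref{exist} and discs $E_1,\dots,E_c$ from Theorem~\ref{cut}. We use $c=n$ for the sphere and $c=2\lceil n/2\rceil$ for $\R^n$. Put $J_i=f(E_i)$, and let $\rho_i\ge0$ be a PL function on $E_i$ vanishing exactly on $\partial E_i$.

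Slide $E_i$ in both directions by all distances up to $\eps\rho_i$. By Lemma~\ref{slide}, for small $\eps$ this sweeps out $n$-balls $\Lambda_i$ that meet each other only in $\Sigma$. The disc $E_i$ divides $\Lambda_i$ into two halves. The sphere $\partial\Lambda_i$ consists of two \emph{faces}, each mapped by $f$ homeomorphically onto $J_i$. Put $M_0=M\setminus\bigcup\inte\Lambda_i$.

If a graph leaf $\Gamma$ meets $l$ of the open discs $\inte E_i$, then $\Gamma\cap M_0$ is a forest by Claim~2 of Theorem~\ref{cut}. It has $\chi(\Gamma)+l\le l$ components. Every center lies on some $E_i$ by Claim~3, and each $E_i$ meets a fiber at most once. Therefore
\begin{equation}\label{forest}
f^{-1}(y)\cap M_0\ \text{is a forest with at most $|\{i:y\in J_i\}|$ components.}
\end{equation}

In the target put
$$
G_i=\{f(x)-te_n: x\in E_i,\ 0\le t\le\eps\rho_i(x)\}.
$$
The projection $\pr$ is locally injective on $\inte J_i$. So the proof of Lemma~\ref{slide}, applied to vertical lines, shows that for small $\eps$ these segments are disjoint. Thus $G_i$ is an $n$-ball bounded by $J_i$ and by a lower disc $J_i^-$.

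\subsection{Maps to the sphere}

Regard a large cube around $Q$ as a part of $S^n$, and put $h=f$ on $M_0$. Map $E_i$ onto $J_i^-$ by $x\mapsto f(x)-\eps\rho_i(x)e_n$. By coning, map one half of $\Lambda_i$ homeomorphically onto $G_i$, and the other half onto the ball $\overline{S^n\setminus G_i}$.

Then $h$ maps $\inte\Lambda_i$ bijectively onto $S^n\setminus J_i$. By~\eqref{forest}, every fiber of $h$ is a forest with at most $c$ components. It remains to apply Lemma~\ref{cohen}.

\subsection{Maps to Euclidean space}

Some top simplex of $Q$ borders the unbounded component of $\R^n\setminus Q$, say from below it; otherwise reflect the last coordinate. By Claim~4 of Theorem~\ref{cut}, we may assume that its interior contains an $(n-1)$-simplex $R$ that lies in all $\inte J_i$ and over which $f$ is a trivial circle bundle.

Remove from a large cube a thin tunnel that starts at its boundary, avoids $Q$, and ends in a short vertical prism standing on $R$. We obtain a ball $Z\supset Q$ with $Q\cap\partial Z=R$. Put $R^*=\overline{\partial Z\setminus R}$, and choose a homeomorphism $\psi\colon R\to R^*$ fixed on $\partial R$.

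For small $\eps$ the ball $G_i$ lies in $Z$ and meets $\partial Z$ exactly in $R$. Hence $C_i=\overline{Z\setminus G_i}$ is a ball. It is bounded by $J_i^-$ and by the disc $(J_i\setminus R)\cup R^*$.

Number the balls $\Lambda_i$ in their cyclic order over $R$. The set $f^{-1}(R)\cap M_0$ consists of $c$ gaps between consecutive balls, each of the form $R\times[0,1]$. Since $c$ is even, we can take the gaps between $\Lambda_{2j-1}$ and $\Lambda_{2j}$ for $j=1,\dots,c/2$. Put $h=\psi\circ f$ on these gaps and $h=f$ on the rest of $M_0$. This map is continuous, because $\psi$ fixes $\partial R$.

Now $h$ maps one face of each $\Lambda_i$ homeomorphically onto $J_i$, and the other onto $(J_i\setminus R)\cup R^*$. Map $E_i$ onto $J_i^-$ as before, and map the two halves of $\Lambda_i$ homeomorphically onto $G_i$ and $C_i$ respectively. Then $\inte\Lambda_i$ is mapped bijectively onto $\inte Z\setminus J_i$.

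The fiber over an interior point of $R$ or of $R^*$ consists of $c/2$ arcs. By~\eqref{forest}, every other fiber is a forest with at most $c$ components. Lemma~\ref{cohen} completes the proof. \qed

\section{Proof of Theorem~\ref{lower}}

Put $M=\mathbb CP^p\times(S^1)^{n-2p}$ and embed it smoothly in $\R^N$, $N\ge2p$. Let $\nu$ be its normal bundle in $\R^n\times\R^N$, of rank $N$, and let $u$ be the Thom class of $\nu$ modulo $p$. If $a$ generates $H^2(\mathbb CP^p;\mathbb F_p)$, then
\begin{equation}\label{thom}
P^1u=-(p+1)a^{p-1}u\ne0,
\end{equation}
see~\cite[\S19]{ms1974}; for $p=2$ read $Sq^2$ for $P^1$. This characteristic class is used in~\cite{kar2010} to find $p$-fold points. We show that for maps to $\R^n$ it forces $2p$-fold points.

Suppose that a continuous map $f\colon M\to\R^n$ has multiplicity at most $2p-1$. Every $x\in M$ has a local degree $\deg_xf$, and these degrees sum to zero over each fiber. Call $x$ \emph{essential} if $\deg_xf\ne0$.

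Essential points exist. Otherwise, for a fine triangulation of $\R^n$, Hopf's extension theorem lets us push $f$ off the interior of each $n$-simplex. Since $f$ has finite fibers, the preimages of the open stars then split into small disjoint open sets. This gives arbitrarily fine covers of $M$ of multiplicity at most $n$, contradicting $\dim M=n$.

In any open subset of $\R^n$ take a point $y'$ with the greatest number of essential preimages. Near each of them, every point close to $y'$ has at least one essential preimage, and hence exactly one. These preimages form continuous local sections of $f$. By invariance of domain, $f$ is a local homeomorphism at the essential preimages of $y'$, so their degrees are $\pm1$.

Taking $y'$ close to an arbitrary point $y$, we obtain $\sum_{x\in f^{-1}(y)}|\deg_xf|\le2p-1$. So the positive degrees over $y$ sum to at most $p-1$, and the same holds for the absolute values of the negative ones.

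For $v\in\R^N$ let $[v]$ be its image in $S^N=\R^N/\{|v|\ge1\}$. Define
$$
\Psi\colon\R^n\times\R^N\to\mathcal Z,\qquad
\Psi(y,z)=\sum_{x\in f^{-1}(y)}\deg_xf\cdot\left[\frac{x-z}{\eps}\right].
$$
The compact space $\mathcal Z$ carries the topology of weak convergence of measures, so $\Psi$ is continuous by the additivity of local degrees.

Extend $f$ continuously to $\bar f\colon\R^N\to\R^n$. The homeomorphism $(y,z)\mapsto(y-\bar f(z),z)$ takes the graph of $f$ to $0\times M$. Hence the graph has arbitrarily thin neighborhoods homeomorphic to the disc bundle of $\nu$. For small $\eps$ the map $\Psi$ is zero outside the interior of such a neighborhood. So it defines a map from the Thom space of $\nu$ to $\mathcal Z$.

Let $\iota\in H^N(\mathcal Z;\mathbb F_p)$ be the restriction of the fundamental class of $K(\mathbb Z,N)$. Then $\Psi^*\iota$ is a multiple of $u$. Take a point $x$ of degree $\pm1$ and a small $N$-disc in $\{f(x)\}\times\R^N$ that meets the graph only at $(f(x),x)$. Choose the neighborhood of the graph so thin that it misses the boundary of this disc. Modulo its boundary, the disc is mapped by $\Psi$ to a generator of $H_N(K(\mathbb Z,N))$. So $\Psi^*\iota$ is a nonzero multiple of $u$.

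But $P^1\iota=0$ by Lemma~\ref{cycles}. Hence $P^1u=0$, contradicting~\eqref{thom}. \qed

\end{document}
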